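# Asymptotic completeness fails for three particles with general dispersion relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Short-range $N$-body systems with quadratic kinetic energy are asymptotically complete. Whether this holds for general dispersion relations has been open for $N\ge3$. We show that it fails for three particles, on $\mathbb R^d$ and on $\mathbb Z^d$ for every $d\geq 1$, with smooth dispersion relations and real Schwartz pair potentials. It also fails for an explicit hard-core chain with cosine dispersion relations, whatever finite-range potentials are added. In the missing states, one particle shuttles forever between the other two while they recede. The proof adapts Nakamura's expanding-tube propagation observable to a motion with infinitely many collisions.

## 1. The problem and the results

Let $X=\mathbb R$ or $\mathbb Z$, and let $D_j$ be the momentum of the particle at $x_j\in X^d$. On $L^2(X^{3d})$ consider
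$$H=\sum_{j=1}^3E_j(D_j)+V_{12}(x_2-x_1)+V_{23}(x_3-x_2)+V_{13}(x_3-x_1).\tag{1}$$

### Previous results

For quadratic $E_j$ and any number of particles, asymptotic completeness was proved for short-range potentials by Sigal–Soffer [16] and Graf [11]. Dereziński [7] proved it for long-range decay $|x|^{-\mu}$ with $\mu>\sqrt3-1$. For singular potentials and hard cores see [12]. Yafaev's counterexamples [18] need slow decay, $\mu<1/2$.

For general $E_j$, the problem beyond two particles is stated as open in [8] and [1, §7.2]. The known results are positive and conditional.

- Mourre estimates hold under structural assumptions (Dereziński [6], Gérard [10], Damak [5]).
- Zielinski [19] proved completeness for one dispersive particle among classically moving centres, under convexity hypotheses.
- Dybalski–Gérard [9] obtained propagation estimates away from collisions.
- Breeling–Soffer [3] proved completeness at negative energies for a particular three-body model.
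- The strongest result I know is that of Soffer–Wu [17]. It gives three-body completeness in $\mathbb R^3$ under assumptions on the two-body subsystems, including absence of threshold resonances and $t^{-3/2}$ local decay.

To my knowledge, no short-range counterexample was known in any dimension.

### Statements

For $\mathcal C\in\{(12)(3),(23)(1),(13)(2),(1)(2)(3)\}$, let $H_{\mathcal C}$ be $H$ without the interactions between different clusters. A *comparison dynamics* is
$$U_{\mathcal C}(t)=e^{-itH_{\mathcal C}-iS(t)},$$
where $S(t)$ is a smooth real function of the cluster momenta with $\nabla S(t)=o(t)$ locally uniformly. The short-range choice is $S=0$. The definition also allows the usual long-range modifiers.

Let $\mathcal H_b$ be the direct integral, over the total momentum, of the pure point subspaces of the fibres of $H$. Write $\Psi_t=e^{-itH}\Psi$. Asymptotic completeness implies that for each $\Psi\perp\mathcal H_b$ there are vectors $\Xi_{\mathcal C}$ with
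$$\Big\|\Psi_t-\sum_{\mathcal C}U_{\mathcal C}(t)\Xi_{\mathcal C}\Big\|\to0\qquad(t\to+\infty).\tag{2}$$
We disprove this weaker property.

Write $x_j=(y_j,x_j^\perp)\in X\times X^{d-1}$, and put
$$r=y_2-y_1,\qquad s=y_3-y_2,\qquad L=r+s,\qquad \mathsf v=(\partial_1E_2)(D_2).$$
Thus $\mathsf v$ is the velocity of particle 2 along the first axis.

**Definition.** A *shuttle subspace* is an infinite-dimensional closed subspace, invariant under $e^{-itH}$ and translations, with the following property. There is $c_0<1$ such that every $\Psi$ in it satisfies, as $t\to+\infty$:

1. $1(\min(r,s)\le R)\Psi_t\to0$ for every $R$;
2. $1(\max_j|y_j|>c_0t)\Psi_t\to0$;
3. $1(|\mathsf v^2-1|>\varepsilon)\Psi_t\to0$ for every $\varepsilon>0$;
4. $\Psi\perp\mathcal H_b$, and $\langle\Psi_t,U_{\mathcal C}(t)\Xi\rangle\to0$ for every comparison dynamics and every $\Xi$.

So all three particles separate, and particle 2 has speed 1 but stays between two slower particles. By property 4, no nonzero vector of a shuttle subspace satisfies (2).

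Throughout, $V_{13}$ is any real $C^1$ function on $\mathbb R^d$ that vanishes at infinity and satisfies $|\nabla V_{13}(x)|\le C\langle x\rangle^{-1-\mu}$ for some $\mu>0$. In particular $V_{13}=0$ is allowed. We may assume $\mu\le1/4$.

**Theorem 1.** *Let $d\ge1$ and $X=\mathbb R$ or $\mathbb Z$. There are smooth, real, even functions $E_1,E_2,E_3$ and real Schwartz functions $V_{12},V_{23}$ such that $H$ has a shuttle subspace for every $V_{13}$. If $X=\mathbb R$, then $E_j(p)=|p|^2$ outside a compact set. If $X=\mathbb Z$, the $E_j$ are periodic.*

**Theorem 2.** *Let $X=\mathbb Z$, $d=1$, $0<\gamma<1$, and*
$$E_2(p)=-\cos p,\qquad E_1(p)=E_3(p)=-\tfrac\gamma2\cos2p.$$
*Let $H$ be the compression of (1) to $\ell^2(\{x_1<x_2<x_3\})$. Then $H$ has a shuttle subspace for all finitely supported real $V_{12},V_{23}$ and every $V_{13}$.*

In Theorem 2, $H_{\mathcal C}$ keeps only the order constraint inside a cluster, and all spaces are embedded in $\ell^2(\mathbb Z^3)$.

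**Scope.** The dispersion relations in Theorem 1 are designed: they are non-convex and affine on some open sets. The two-body subsystems have threshold resonances, so there is no conflict with [17]. Theorem 2 shows that, with hard cores, the effect needs neither affine pieces nor tuned potentials. Neither theorem decides the case $E_j=\sqrt{|p|^2+m_j^2}$ or the case of three nearest-neighbour lattice Laplacians.

### Method

Nakamura [15, §4] localizes a particle in a tube that widens linearly in time around a free trajectory. The widening makes the Heisenberg derivative of the cutoff nonnegative up to an integrable error, even under momentum-dependent long-range perturbations. This controls the dynamics uniformly for all future times.

That argument does not apply directly to a trajectory that keeps meeting collision planes. We apply it to the two outer particles, after attaching particle 2 to them in a mode of the expanding cavity between them. All the collisions are then replaced by one Coulomb-type term in an effective Hamiltonian, which Nakamura's observable tolerates.

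The cavity mode is that of light between receding mirrors (cf. Moore [14]), and it is used like an Isozaki–Kitada identification [13]. The mechanism is analogous to the wave attractors of [4]. In Section 5 we read off a potential from a prescribed solution, in the manner of von Neumann and Wigner [2].

## 2. A criterion

Assume the $E_j$ are smooth and real. Assume they equal $|p|^2$ outside a compact set if $X=\mathbb R$, and are periodic if $X=\mathbb Z$. Let $V_{12},V_{23}$ be real and Schwartz. In the hard-core case put $\Pi_1=1(r\ge1)$ and $\Pi_3=1(s\ge1)$. Otherwise put $\Pi_1=\Pi_3=1$. Let $\Pi=\Pi_1\Pi_3$.

Let $\mathfrak h\subset L^2(X^{3(d-1)})$ consist of the functions of the transverse variables whose momenta lie in a fixed compact set. Let $\mathfrak f\subset\mathfrak h$ be a finite-dimensional space of Schwartz functions. For $d=1$, both spaces are $\mathbb C$. We write $\mathsf E_j(p)=E_j(p,D_j^\perp)$, a bounded operator on $\mathfrak h$ for each real $p$.

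Fix a number $p_*$, an open rectangle $I=I_1\times I_3$, and smooth real functions $\omega_j$ on $I_j$. For $\xi=(\xi_1,\xi_3)\in I$ put
$$T(k,l)=\mathsf E_1(\xi_1-k)+\mathsf E_2(p_*+k-l)+\mathsf E_3(\xi_3+l)-\omega_1(\xi_1)-\omega_3(\xi_3).$$
On $e^{i(\xi_1y_1+p_*y_2+\xi_3y_3)}f(r,s)$, the kinetic energy acts on $f$ as $\omega_1+\omega_3+T(D)$, where $D=(D_r,D_s)$.

An *amplitude* is a function $f(r,s;\xi)$ on $X^2\times I$ with values in the transverse $L^2$ space. Let $\mathcal B$ be the class of amplitudes that are bounded with all derivatives in $\xi$, and also in $r,s$ if $X=\mathbb R$. Write $f\in\mathcal S_r$ if $\langle r\rangle^Nf\in\mathcal B$ for all $N$, and define $\mathcal S_s$ likewise. Fix a smooth $\vartheta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

The following hypotheses say that particles 1 and 3 are receding perfect mirrors.

**(M1)** The velocities $v_j=\omega_j'(\xi_j)$ satisfy $-1<v_1<0<v_3<1$.

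**(M2)** There are nonzero $\mathfrak f$-valued trigonometric polynomials $G_\pm(r,s)$, independent of $\xi$. At each frequency $(k,l)$ of $G_\pm$, and for all $\xi\in I$,
$$\mathsf E_1(\xi_1-k)=\omega_1(\xi_1),\quad \mathsf E_3(\xi_3+l)=\omega_3(\xi_3),\quad \mathsf E_2(p_*+k-l)=0,\quad \mathsf E_2'(p_*+k-l)=\pm1.$$
In particular, at these frequencies $T=0$ and $\nabla T=u_\pm:=(\pm1-v_1,\ v_3\mp1)$.

**(M3)** There are $\mathfrak f$-valued amplitudes
$$\Phi_1=\vartheta(r)(\alpha_+G_++\alpha_-G_-)+N_1+\Phi_1^0,\qquad 
\Phi_3=\vartheta(s)(\beta_+G_++\beta_-G_-)+N_3+\Phi_3^0$$
with $\Pi_j\Phi_j=\Phi_j$ and
$$\Pi_1(T(D)+V_{12})\Phi_1=0,\qquad \Pi_3(T(D)+V_{23})\Phi_3=0.$$
Here $\Phi_1^0\in\mathcal S_r$ and $\Phi_3^0\in\mathcal S_s$. The $N_j$ are trigonometric polynomials with fixed frequencies, and they vanish in the hard-core case. We require $T=\partial_kT=0$ at the frequencies of $N_1$, and $T=\partial_lT=0$ at those of $N_3$. The scalars $\alpha_\pm,\beta_\pm$ and the coefficients of $N_j$ are smooth in $\xi$.

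**(M4)** The fluxes balance:
$$(1-v_1)|\alpha_+|^2=(1+v_1)|\alpha_-|^2>0,\qquad (1-v_3)|\beta_+|^2=(1+v_3)|\beta_-|^2>0.$$

**Proposition 3.** *Under (M1)–(M4), $H$ has a shuttle subspace for every $V_{13}$.*

We prove this in Sections 3 and 4. We shrink $I$ freely, so all estimates are uniform in $\xi$.

## 3. The cavity mode

Put
$$\rho=(1+r^2+s^2)^{1/2},\qquad \sigma=\frac{\rho}{\rho+r^2}+\frac{\rho}{\rho+s^2}.$$
Then $\sigma\ge c/\rho$ and $\sigma\ge\langle r\rangle^{-2}+\langle s\rangle^{-2}$. For amplitudes, $f=O(g)$ means that $f$ and each of its $\xi$-derivatives is bounded in norm by a multiple of $g$. We write $\equiv$ for equality modulo $O(\rho^{-3/2}\sigma)$.

Each multiplier $S(k,l)$ used below is a sum of functions of $k$, of $l$ and of $k-l$. Each of these is either smooth and periodic, or a polynomial of degree at most 2 plus a $C_c^\infty$ function. Hence $S(D)$ is a differential operator of order at most 2 plus a convolution with a measure having finite moments of all orders. Two facts follow for $\mathfrak h$-valued amplitudes.

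**(F1)** $S(D)$ preserves $\mathcal B$, $\mathcal S_r$ and $\mathcal S_s$. The commutator $[S(D),\vartheta(r)]$ maps $\mathcal B$ to $\mathcal S_r$, and likewise for $s$.

**(F2)** Let $f\in\mathcal B$, and let $b$ be a scalar function on $\mathbb R^2$ whose second derivatives are $O(\rho^{-3/2}\sigma)$. Then
$$S(D)(bf)\equiv b\,S(D)f-i\nabla b\cdot(\nabla S)(D)f.$$

Fact (F2) is Leibniz's rule together with Taylor's formula inside the convolution. The remainder is controlled because a translation by $x'$ changes $\rho^{-3/2}\sigma$ by at most a factor $C\langle x'\rangle^N$.

### Construction

Let
$$m_\pm=\frac{1\mp v_3}{1\mp v_1},\qquad \Lambda=\frac{m_-}{m_+}>1.$$
By (M4), $|\alpha_+\beta_-/(\alpha_-\beta_+)|=\Lambda^{-1/2}$. So there is a smooth **real** function $\nu(\xi)$ such that
$$\Lambda^{z}=\frac{\alpha_+\beta_-}{\alpha_-\beta_+},\qquad z=-\tfrac12+i\nu.$$
After multiplying $\Phi_3$ by a smooth nonvanishing function of $\xi$, we have
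$$\beta_\pm=\alpha_\pm m_\pm^z\quad\text{for both signs}.$$
Therefore the functions $\mathsf b_\pm(\tau)=\alpha_\pm(1+(m_\pm-1)\tau)^z$, which are smooth near $[0,1]$, satisfy
$$\mathsf b_\pm(0)=\alpha_\pm,\qquad \mathsf b_\pm(1)=\beta_\pm.\tag{3}$$

Choose $\zeta\in C_c^\infty$ equal to 1 near $[0,1]$ and supported where $\mathsf b_\pm$ are smooth. Choose $\chi_0\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. Define
$$b_0=\vartheta(L-1)\zeta(r/L)L^{-1/2},\qquad b_\pm=b_0\,\mathsf b_\pm(r/L),$$
$$n_1=b_0\,\chi_0(r/\sqrt L),\qquad n_3=b_0\,\chi_0(s/\sqrt L).$$
On the support of $b_0$, $L$ is comparable to $\rho$. The $j$-th derivatives of $b_0$ and $b_\pm$ in $(r,s)$ are $O(\rho^{-1/2-j})$.

Put $f_\pm=\vartheta(r)\vartheta(s)G_\pm$, $f_1=\vartheta(s)\Phi_1^0$ and $f_3=\vartheta(r)\Phi_3^0$. The cavity mode is
$$a=b_+f_++b_-f_-+b_0(f_1+f_3)+n_1N_1+n_3N_3.$$
It satisfies $\Pi a=a$. Let $K=T(D)+V_{12}+V_{23}$ and $W(\xi)=-\nu\,(v_3-v_1)$.

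**Lemma 4.**

*(a) $a=b_+f_++b_-f_-+O(\rho^{-1/2}\sigma)$.*

*(b) $\Pi Ka\equiv W\langle L\rangle^{-1}a$.*

*(c) $V_{12}a$ and $V_{23}a$ are $O(\rho^{-1/2}\sigma)$. So is $S(D)a$, if $S$ vanishes at the frequencies of $G_+$ and $G_-$.*

*Proof.* We have $\sigma\ge c$ on the supports of $n_1$ and $n_3$, and elements of $\mathcal S_r+\mathcal S_s$ are $O(\sigma)$. This gives (a).

The second derivatives of $n_1,n_3$ are $O(\rho^{-3/2}\sigma)$, so (F2) applies to every term of $a$. By (F1), if $S$ takes the same scalar value $S_\pm$ at all frequencies of $G_\pm$, then
$$S(D)f_\pm\in S_\pm f_\pm+\mathcal S_r+\mathcal S_s.\tag{4}$$
This gives (c). We prove (b) in three steps.

*Step 1: the terms $N_j$.* We have $T(D)N_1=(\partial_kT)(D)N_1=0$ and $\partial_sn_1=O(\rho^{-3/2}\sigma)$. By (F2), $T(D)(n_1N_1)\equiv0$. Also, $V_{12}(n_1-b_0)$ and $V_{23}n_1$ decay faster than any power of $\rho$. Hence
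$$K(n_1N_1)\equiv b_0V_{12}N_1,\qquad\text{and likewise}\qquad K(n_3N_3)\equiv b_0V_{23}N_3.$$

*Step 2: transport.* For $r,s\ge0$ and $L\ge2$ we have $b_\pm=\alpha_\pm L^{-i\nu}(s+m_\pm r)^z$. Moreover
$$u_\pm\cdot\nabla(s+m_\pm r)=0,\qquad u_\pm\cdot\nabla L=v_3-v_1.$$
So $-iu_\pm\cdot\nabla b_\pm=WL^{-1}b_\pm$ there. By (F2) and (4),
$$K(b_\pm f_\pm)\equiv b_\pm Kf_\pm+W\langle L\rangle^{-1}b_\pm f_\pm,\qquad K(b_0f_j)\equiv b_0Kf_j.$$
With (a) and Step 1, this gives $Ka-W\langle L\rangle^{-1}a\equiv\mathcal E$, where
$$\mathcal E=\sum_\pm b_\pm Kf_\pm+b_0\,(Kf_1+V_{12}N_1+Kf_3+V_{23}N_3).$$

*Step 3: reflection.* Consider the part of $\operatorname{supp}b_0$ where $r\le s$. There $s\ge c\rho$, so elements of $\mathcal S_s$ are negligible. By (F1) we may drop $V_{23}$, the term $Kf_3$, and the factors $\vartheta(s)$.

Put $K_1=T(D)+V_{12}$. Then $K_1(\vartheta(r)G_\pm)\in\mathcal S_r$, and $b_\pm-\alpha_\pm b_0=O(|r|\rho^{-3/2})$ by (3). So in this region
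$$\mathcal E\equiv b_0\Big(\sum_\pm\alpha_\pm K_1(\vartheta(r)G_\pm)+K_1\Phi_1^0+V_{12}N_1\Big)=b_0K_1\Phi_1.$$
By (M3), $\Pi$ annihilates the right side. Where $s<r$, argue in the same way with $\Phi_3$, using $b_\pm-\beta_\pm b_0=O(|s|\rho^{-3/2})$. ∎

### The identification operator

Define the line norm $\|f\|_L^2=\int_X\|f(r,L-r)\|^2\,dr$. Integrals over $\mathbb Z$ are sums. We have $\rho\ge c\langle L\rangle$ and
$$\rho^{-1}\sigma^2\le2(\rho+r^2)^{-1}+2(\rho+s^2)^{-1}.$$
Also $a=O(L^{-1/2})$, and its support meets each line in a set of length $O(L)$. Hence, for all multi-indices $\kappa$,
$$\|\partial_\xi^\kappa a\|_L\le C_\kappa,\qquad \|\rho^{-1/2}\sigma\|_L\le C\langle L\rangle^{-1/4},\qquad \|\rho^{-3/2}\sigma\|_L\le C\langle L\rangle^{-5/4}.\tag{5}$$

Write $y=(y_1,y_3)$, so that $L=y_3-y_1$. Fix $\xi^0\in I$ and $\chi\in C_c^\infty(I)$ equal to 1 near $\xi^0$. For $u\in L^2(X^2)$ set
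$$\operatorname{Op}(f)u=(2\pi)^{-2}e^{ip_*y_2}\int e^{i\xi\cdot y}f(r,s;\xi)\chi(\xi)\hat u(\xi)\,d\xi,\qquad J=\operatorname{Op}(a).$$

Suppose $f$ and all its $\xi$-derivatives have line norm $O(\langle L\rangle^{-m})$. Integration by parts in $\xi$ gives
$$\operatorname{Op}(f)u=e^{ip_*y_2}\int\check f(r,s;y')u(y-y')\,dy',\qquad \|\check f(\cdot\,;y')\|_L\le C_N\langle L\rangle^{-m}\langle y'\rangle^{-N}.$$
The inequalities of Minkowski, Young and Peetre now give the following.

**(K1)** $\operatorname{Op}(f)\langle L\rangle^m$ is bounded. In particular, $J$ is bounded.

**(K2)** If $g'(L)=O(\langle L\rangle^{-m})$, then $(g(L)J-Jg(L))\langle L\rangle^m$ is bounded.

**(K3)** $\|1_\Sigma(y)J1_{\Sigma'}(y)\|\le C/\operatorname{dist}(\Sigma,\Sigma')$.

The same kernel bounds, with $m=0$, hold for multipliers $\phi(D_y)$ with $\phi\in C_c^\infty$. So (K2) and (K3) hold for them too, and they preserve the spaces weighted by powers of $\langle L\rangle$.

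Extend $h_0=\omega_1+\omega_3$ and $W$ from a neighbourhood of $\operatorname{supp}\chi$ to real functions in $C_c^\infty(I)$. Put $U(L)=V_{13}(L,0)$. The effective Hamiltonian is the bounded self-adjoint operator
$$h=h_0(D_y)+U(L)+\tfrac12\big(\langle L\rangle^{-1}W(D_y)+W(D_y)\langle L\rangle^{-1}\big)\quad\text{on }L^2(X^2).$$

**Lemma 5.** *$J$ maps into the domain of $H$, and $(HJ-Jh)\langle L\rangle^{1+\mu}$ is bounded.*

*Proof.* By Lemma 4(b), in the sense of distributions,
$$HJ=Jh_0(D_y)+\langle L\rangle^{-1}JW(D_y)+V_{13}J+\operatorname{Op}(e),\qquad e=O(\rho^{-3/2}\sigma).$$
The right side is bounded, which proves the domain statement. By (5) and (K1), $\operatorname{Op}(e)\langle L\rangle^{5/4}$ is bounded.

Next, $|V_{13}-U(L)|\le C|x_3^\perp-x_1^\perp|\langle L\rangle^{-1-\mu}$, and $a$ takes values in $\mathfrak f$. So $(V_{13}-U)J\langle L\rangle^{1+\mu}$ is bounded by (K1). Finally, use (K2) to commute $U$ and $\langle L\rangle^{-1}$ through $J$, and $\langle L\rangle^{-1}$ through $W(D_y)$. ∎

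## 4. The monotone observable

Let $v^0=(v_1^0,v_3^0)=\nabla h_0(\xi^0)$. Choose $\delta>0$ with
$$v_3^0-v_1^0>2\delta,\qquad c_0:=\max_j|v^0_j|+2\delta<1.$$
Choose a real $\phi\in C_c^\infty$ equal to 1 near $\xi^0$, supported where $\chi=1$ and $|\nabla h_0-v^0|<\delta/4$. Choose a real $\eta\in C_c^\infty((\delta^2/4,\delta^2))$ with $\int\eta^2=1$. For $t\ge1$ define
$$Y=\frac yt-v^0,\qquad \Theta_t=\int_{|Y|^2}^\infty\eta^2,\qquad \Gamma(t)=\phi(D_y)\Theta_t\phi(D_y),\qquad F(t)=J\Gamma(t)J^*.$$
Here $\Gamma(t)$ is Nakamura's expanding-tube observable. Since $L\ge ct$ on $\operatorname{supp}\Theta_t$,
$$\|\langle L\rangle^{-m}\Gamma(t)\|\le C_mt^{-m}\qquad(m\ge0).\tag{6}$$

**Lemma 6.** $\partial_tF+i[H,F]\ge-Ct^{-1-\mu}$.

*Proof.* Taylor's formula gives $i[h_0(D_y),\Theta_t]=\nabla\Theta_t\cdot\nabla h_0(D_y)+O(t^{-2})$ in norm. Choose a real vector field $\tilde v\in C_c^\infty$ with $|\tilde v|\le\delta/4$ that equals $\nabla h_0-v^0$ on $\operatorname{supp}\phi$. Write $\eta_t=\eta(|Y|^2)$. Since $[\eta_t,\tilde v(D_y)]=O(t^{-1})$,
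$$\partial_t\Gamma+i[h_0(D_y),\Gamma]=\frac2t\,\phi(D_y)\,\eta_t\Big(|Y|^2-\operatorname{Re}\,Y\cdot\tilde v(D_y)\Big)\eta_t\,\phi(D_y)+O(t^{-2}).$$
On $\operatorname{supp}\eta_t$ we have $\delta/2\le|Y|\le\delta$. On functions supported there, the bracket is at least $\delta^2/4-\delta\cdot\delta/4=0$. So the first term is nonnegative.

By (K2), $[U,\Gamma]=O(t^{-1-\mu})$ and $[\langle L\rangle^{-1},\Gamma]=O(t^{-2})$.

The kernel of $[W(D_y),\Theta_t]$ at $(y,y-y')$ is $O(t^{-1}\langle y'\rangle^{-N})$. It vanishes unless $y$ or $y-y'$ lies in $\operatorname{supp}\Theta_t$, and in that case $\langle L\rangle^{-1}\le C\langle y'\rangle/t$. Hence $\langle L\rangle^{-1}[W(D_y),\Gamma]=O(t^{-2})$. Altogether,
$$\partial_t\Gamma+i[h,\Gamma]\ge-Ct^{-1-\mu}.$$

With $\mathcal R=HJ-Jh$ we have
$$\partial_tF+i[H,F]=J\big(\partial_t\Gamma+i[h,\Gamma]\big)J^*+i\big(\mathcal R\Gamma J^*-J\Gamma\mathcal R^*\big).$$
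By Lemma 5 and (6), $\|\mathcal R\Gamma\|\le Ct^{-1-\mu}$. ∎

**Lemma 7.** $\limsup_{t\to\infty}\|F(t)\|>0$.

*Proof.* On the line $r+s=L$, write $G_\pm=\sum_pg_{\pm,p}(L)e^{ipr}$ with distinct frequencies $p=k-l$. By the last condition in (M2), no $p$ occurs for both signs.

Some $g=g_{+,p}$ is a nonzero trigonometric polynomial. So there are $L_n\in X$ with $L_n\to\infty$ and $\|g(L_n)\|\ge c>0$. Put $t_n=L_n/(v_3^0-v_1^0)$. Choose $y^n\in X^2$ with $y_3^n-y_1^n=L_n$ and $y^n=t_nv^0+O(1)$.

Let $\hat u=\psi(\xi)\overline{\mathsf b_+(1/2;\xi)}$, where $\psi\ge0$ is a nonzero bump function supported where $\phi=1$. Put $u_n=u(\cdot-y^n)$. Then $\Theta_{t_n}^{1/2}u_n-u_n\to0$, so
$$\|F(t_n)\|^{1/2}\|u\|\ge\|J\phi(D_y)\Theta_{t_n}^{1/2}u_n\|=\|Ju_n\|+o(1).$$

Fix $y'$ and take $y=y^n+y'$. By Lemma 4(a), (5) and the Riemann–Lebesgue lemma, the integral of $|Ju_n|^2$ over $y_2$ and the transverse variables equals
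$$\sum_{\pm,p}\|g_{\pm,p}(L)\|^2\int_0^1\Big|(2\pi)^{-2}\int e^{i\xi\cdot y'}\mathsf b_\pm(\tau;\xi)\hat u(\xi)\,d\xi\Big|^2d\tau+o(1).$$
For the sign $+$, the inner integral is nonzero at $y'=0$, $\tau=1/2$. So the expression has a positive lower limit for all $y'$ in a neighbourhood of $0$ in $X^2$. Fatou's lemma gives $\liminf\|Ju_n\|>0$. ∎

### Proof of Proposition 3

By Lemma 6, for some $C'$ the bounded family $e^{itH}F(t)e^{-itH}-C't^{-\mu}$ is nondecreasing. It therefore has a strong limit $F^+$, and
$$F^+\ge e^{itH}F(t)e^{-itH}-C't^{-\mu}\qquad(t\ge1).$$
By Lemma 7, $F^+\ne0$.

The vectors with properties 1–4 form a closed subspace invariant under $e^{-itH}$ and translations. Translations have no eigenvectors, so this subspace is infinite-dimensional if it is nonzero. It remains to check properties 1–4 for $\Psi=F^+\Psi'$. For such a vector,
$$\Psi_t-F(t)\Psi'_t\to0.\tag{7}$$

*Property 1.* By Lemma 4(a), $1(\min(r,s)\le R)\,a=O(\rho^{-1/2}\sigma)$. By (5), (K1) and (6), $\|1(\min(r,s)\le R)F(t)\|=O(t^{-1/4})$. Now use (7).

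*Property 2.* By (K3), $\|1(|Y|>2\delta)F(t)\|\to0$. This bounds $y_1$ and $y_3$. By property 1, $y_2$ lies between them with probability tending to one.

*Property 3.* Let $Z_0=\mathsf v^2-1$. By (M2), it acts on amplitudes as a multiplier that vanishes at the frequencies of $G_\pm$. By Lemma 4(c), (5), (K1) and (6), $\|Z_0F(t)\|=O(t^{-1/4})$.

*Property 4.* We treat three cases.

(i) Let $\Xi\in\mathcal H_b$. Approximating by eigenvectors in each fibre and using dominated convergence gives $\sup_t\|1(|r|>R)\Xi_t\|\to0$ as $R\to\infty$. By property 1, the constant $\langle\Psi,\Xi\rangle=\langle\Psi_t,\Xi_t\rangle$ is zero.

(ii) Let $\mathcal C=(1)(2)(3)$ or $(13)(2)$, so that particle 2 is free. On vectors with Fourier transform in $C_c^\infty$, we have $U_{\mathcal C}(t)^*(y_2/t)U_{\mathcal C}(t)\to\mathsf v$. This implies strong resolvent convergence. Take a real $f\in C_c(-1,1)$ equal to 1 on $[-c_0,c_0]$. By properties 2 and 3,
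$$\langle\Psi_t,U_{\mathcal C}(t)\Xi\rangle=\langle\Psi_t,f(y_2/t)U_{\mathcal C}(t)\Xi\rangle+o(1)=\langle f(\mathsf v)\Psi_t,U_{\mathcal C}(t)\Xi\rangle+o(1)\to0.$$

(iii) Let $\mathcal C=(12)(3)$; the case $(23)(1)$ is symmetric. Let $l$ run over the distinct second components of the frequencies of $G_\pm$. We may assume $I_1$ was taken so small that the intervals $I_1+p_*-l$ are disjoint. Then there is a real $\lambda\in C_c^\infty$ with $\lambda(\xi_1+p_*-l)=\omega_1(\xi_1)$ for all these $l$ and all $\xi$ near $\operatorname{supp}\chi$.

Let $H_{12}$ be the Hamiltonian of the pair, and put $Z=H_{12}-\lambda(D_{y_1}+D_{y_2})$. This operator is self-adjoint and commutes with $U_{\mathcal C}(t)$. On amplitudes it acts as $\Pi_1(S(D)+V_{12})$, where $S$ vanishes at the frequencies of $G_\pm$ by (M2). As for $Z_0$, we get $\|ZF(t)\|\to0$.

By (7), it follows that $\langle\Psi_t,U_{\mathcal C}(t)\Xi\rangle\to0$ for all $\Xi\in\overline{\operatorname{Ran}Z}$. On $\ker Z$, the operator $U_{\mathcal C}(t)$ acts as a unimodular function of $D_1+D_2$ and $D_3$. It leaves the distribution of $r$ unchanged, so property 1 gives the same conclusion there. ∎

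## 5. Proof of Theorem 1

We need a Schwartz potential that reflects perfectly for an open set of momenta of the mirror particle. We construct a totally reflected wave with compact Fourier support. If the mirror's dispersion relation is affine on the relevant bands, this one wave serves all those momenta.

### An explicit mirror

Fix $\theta$ with $\theta(-\infty)=0$ and $\theta(+\infty)=1$, such that $\theta'$ is a nonnegative Schwartz function with Fourier support in $[-1/8,1/8]$. Then $0\le\theta\le1$ and $\theta'\le1/(8\pi)$.

Let $|v|<1$, $c_\pm=\sqrt{1\pm v}$, $M\in\{1,2,\dots\}$, $\varsigma=\pm1$ and $|\tau|\le1$. Define
$$A(r)=\cos(Mr)\big(\theta'''\sin8Mr-2c_+c_-\theta'\cos4Mr\big),\qquad B(r)=\cos(Mr)\big(\theta+\theta'\sin8Mr\big),$$
$$V^{v,M}(r,\tau)=-\frac{\tau A(r)}{2+\tau B(r)},$$
$$g=c_+e^{2i\varsigma Mr}+ic_-e^{-2i\varsigma Mr},\qquad \varphi_\varsigma^{v,M}(r,\tau)=g\cdot(2\tau+\tau^2B).$$
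The denominator $2+\tau B$ exceeds $1/2$. So $V^{v,M}$ is real, smooth and Schwartz in $r$. It does not depend on $\varsigma$.

Let $\mathcal N=\{\pm1,\pm2,\pm3,\pm5,\pm7,\pm9,\pm11\}$ and $\mathcal N_0=\{\pm1,\pm3\}$. Define a real function $\Omega=\Omega^{v,M}_\varsigma$ on the disjoint intervals $M\mathcal N+[-1/4,1/4]$ by
$$\Omega(\pm2M+q)=q^2,\qquad \Omega(2n\varsigma M\pm M+q)=\Omega_n(q)\quad(|n|=1,3,5),$$
where
$$\Omega_{\pm1}(q)=(\pm1-v)q,\qquad \Omega_{\pm3}(q)=-q^2-2\varsigma(1\pm v),\qquad \Omega_{\pm5}(q)=-q^2.$$

**Lemma 8.** *The Fourier support of $\varphi_\varsigma^{v,M}$ in $r$ lies in $M\mathcal N+[-1/8,1/8]$, and*
$$\big(\Omega_\varsigma^{v,M}(D_r)+V^{v,M}\big)\varphi_\varsigma^{v,M}=0.$$

*Proof.* Expand $gB=\cos(Mr)\sum_nB_ne^{2in\varsigma Mr}$, and expand $gA$ in the same way with coefficients $A_n$. The nonzero coefficients are:

| $n$ | $B_n$ | $A_n$ |
|---|---|---|
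| $1$ | $c_+\theta$ | $-ic_+c_-^2\theta'$ |
| $-1$ | $ic_-\theta$ | $-c_+^2c_-\theta'$ |
| $3$ | $\varsigma c_-\theta'/2$ | $B_3''-c_+^2c_-\theta'$ |
| $-3$ | $i\varsigma c_+\theta'/2$ | $B_{-3}''-ic_+c_-^2\theta'$ |
| $5$ | $-i\varsigma c_+\theta'/2$ | $B_5''$ |
| $-5$ | $-\varsigma c_-\theta'/2$ | $B_{-5}''$ |

Each $B_n$ has Fourier support in $[-1/8,1/8]$. Since $c_\pm^2=1\pm v$, each row satisfies $\Omega_n(D_r)B_n=A_n$. Hence $\Omega(D_r)(gB)=gA$. Also $\Omega(D_r)g=0$. Therefore $\Omega(D_r)\varphi=\tau^2gA=-V\varphi$. ∎

### The Hamiltonian on $\mathbb R^d$

Take $v_1=-1/3$, $v_3=1/2$ and $p_*=500$. Let $I_1=I_3=(p_*-\frac18,p_*+\frac18)$ and $\omega_j(\xi_j)=v_j(\xi_j-p_*)$. Then (M1) holds.

For $|q|\le1/4$ and $|p^\perp|\le1$, prescribe
$$E_j(p_*+n+q,p^\perp)=v_jq\qquad(j=1,3;\ n\in\mathbb Z,\ |n|\le330),$$
$$E_2(p_*+k-l+q,p^\perp)=\Omega^{v_1,1}_{\operatorname{sgn}l}(k+q)+v_1q\qquad(k\in\mathcal N,\ l\in30\mathcal N_0),\tag{8}$$
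$$E_2(p_*+k-l-q,p^\perp)=\Omega^{-v_3,30}_{-\operatorname{sgn}k}(l+q)-v_3q\qquad(k\in\mathcal N_0,\ l\in30\mathcal N).\tag{9}$$

Distinct pairs $(k,l)$ give distinct integers $k-l$. So (8) and (9) overlap only when $k\in\mathcal N_0$ and $l\in30\mathcal N_0$. There both say
$$E_2(p_*+k-l+q,p^\perp)=\operatorname{sgn}(kl)\,q.\tag{10}$$
Each $E_j$ is thus prescribed by polynomials on finitely many disjoint compact sets, all with first coordinate in $(0,1000)$. Extend it in any way to a smooth real even function equal to $|p|^2$ outside a compact set.

Let $w$ be a real Schwartz function on $\mathbb R^{d-1}$ with $|w|\le1$, $w(0)=1$, and Fourier support in the ball of radius $1/8$. For $d=1$ take $w=1$. Define the real Schwartz potentials
$$V_{12}(r,x^\perp)=V^{v_1,1}\big(r,w(x^\perp)\big),\qquad V_{23}(s,x^\perp)=V^{-v_3,30}\big(s,w(x^\perp)\big).$$

Put $w_1=w(x_2^\perp-x_1^\perp)$, $w_2=w(x_2^\perp)$ and $w_3=w(x_3^\perp-x_2^\perp)$. Let $\mathfrak h$ be defined by $|p_j^\perp|\le1$ for $j=1,2,3$. It contains
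$$\mathfrak f=\operatorname{span}\{w_1^iw_2w_3^j:\ i,j\in\{1,2\}\}.$$
Set
$$G_\pm=w_1^2w_2w_3^2\,\cos r\,\cos(30s)\,\cos(2r\pm60s).$$
The frequencies of $G_\pm$ lie in $\mathcal N_0\times30\mathcal N_0$ and have $\operatorname{sgn}(kl)=\pm1$. So (M2) follows from (10) and the prescription of $E_1,E_3$.

Next set
$$\Phi_1=\tfrac12w_2w_3^2\cos(30s)\sum_{\varsigma=\pm1}e^{60i\varsigma s}\varphi_\varsigma^{v_1,1}(r,w_1),$$
$$\Phi_3=\tfrac12w_2w_1^2\cos r\sum_{\varsigma=\pm1}e^{-2i\varsigma r}\varphi_\varsigma^{-v_3,30}(s,w_3).$$
Let $\xi\in I$ and $|q|\le1/8$. For the indices in (8) and (9) respectively,
$$T(k+q,l)=\Omega^{v_1,1}_{\operatorname{sgn}l}(k+q),\qquad T(k,l+q)=\Omega^{-v_3,30}_{-\operatorname{sgn}k}(l+q).$$
So Lemma 8 gives the two equations in (M3).

The terms $2\tau g$ of $\varphi$ produce $N_1$ and $N_3$. Their frequencies satisfy the conditions in (M3), because $\Omega(\pm2M+q)=q^2$. Since $B-\vartheta\cos(Mr)$ is Schwartz, the remaining terms have the required form, with
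$$\alpha_+=\sqrt{1+v_1},\quad\alpha_-=i\sqrt{1-v_1},\quad\beta_+=i\sqrt{1+v_3},\quad\beta_-=\sqrt{1-v_3}.$$
These satisfy (M4). Proposition 3 proves the theorem for $X=\mathbb R$.

### The lattice

Let $\epsilon=10^{-3}$. Replace $E_j(p)$ by $\epsilon E_j(p/\epsilon)$, the two potentials $V(x)$ by $\epsilon V(\epsilon x)$, and each amplitude $f(x)$ by $f(\epsilon x)$. Rescale $p_*$, $I$, $\omega_j$ and $\mathfrak h$ accordingly. This preserves the velocities and (M1)–(M4).

All prescribed momenta now lie in $(0,1)\times(-1,1)^{d-1}$. Extend the prescribed values to smooth, even, periodic functions. A periodic multiplier commutes with restriction to the lattice, so the restricted amplitudes satisfy (M1)–(M4) for $X=\mathbb Z$. The restricted $G_\pm$ are nonzero, since they equal 1 at the origin. Apply Proposition 3. ∎

## 6. Proof of Theorem 2

Take $p_*=\pi/2$ and $\omega_j=E_j$, so that $v_j=\gamma\sin2\xi_j$. Put
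$$G_+=1+(-1)^{r+s},\qquad G_-=(-1)^r+(-1)^s.$$
Then (M1) and (M2) hold for $\xi_1\in(-\pi/2,0)$ and $\xi_3\in(0,\pi/2)$.

For $\xi\in(-\pi/2,0)$, let $v=\gamma\sin2\xi$ and
$$\Omega_\xi(q)=E_1(\xi-q)-E_1(\xi)+\sin q=\sin q\,\big(1-\gamma\sin(2\xi-q)\big).$$
Then $T(k,0)=\Omega_{\xi_1}(k)$ and $T(\pi,l)=\Omega_{-\xi_3}(l)$. Moreover, $T(D)$ commutes with multiplication by $G_+$.

The real zeros of $\Omega_\xi$ are $0$ and $\pi$, with derivatives $1-v$ and $-(1+v)$. There is also a complex zero, given by
$$e^{iq}=\lambda:=-ie^{2i\xi}e^{-\kappa},\qquad\text{where }\cosh\kappa=1/\gamma,\ \kappa>0.$$

Let $V$ be real and finitely supported. The equation $(\Omega_\xi(D_r)+V)\varphi=0$ on $\mathbb Z$ is a five-term recurrence with nonzero extreme coefficients. It has unique solutions $\varphi_+,\varphi_-,\varphi_0$ equal to $1,(-1)^r,\lambda^r$ for large $r$. They are smooth in $\xi$.

**The decaying solution does not vanish at $0$, except for finitely many $\xi$.** Write $\varphi_0(r)=\lambda^rm(r)$, and let $\mathsf S m(r)=m(r+1)$. The recurrence becomes
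$$(\lambda^2\mathsf S-\mathsf S^{-1})\Big(1-\tfrac\gamma2\big(e^\kappa\mathsf S^{-1}+e^{-\kappa}\mathsf S\big)\Big)m+2i\lambda Vm=0,$$
with $m=1$ for large $r$. The coefficient of $\mathsf S^{-2}$ is a nonzero constant. Solving backwards shows that $m(0)$ is a polynomial in $\lambda$. It equals 1 at $\lambda=0$, so it has finitely many zeros.

**The reflected wave.** Require $\alpha_+\varphi_++\alpha_-\varphi_-+\alpha_0\varphi_0$ to vanish at $r=0$ and $r=-1$. These are two linear equations in three unknowns. Choose an open interval of $\xi$ on which this system has constant rank and $\varphi_0(0)\ne0$. After shrinking the interval, there is a smooth nonzero solution. It has $(\alpha_+,\alpha_-)\ne0$, because $\varphi_0(0)\neq0$.

Let $\varphi$ be this combination multiplied by $1(r\ge1)$. Then $(\Omega_\xi(D_r)+V)\varphi=0$ on $r\ge1$, and $\varphi-\vartheta(r)(\alpha_++\alpha_-(-1)^r)$ decays exponentially, with all its $\xi$-derivatives.

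**Flux balance.** Take a real $f\in C_c^\infty(\mathbb R)$ equal to 1 near $0$. Since $V$ is real,
$$\sum_r\overline{\varphi(r)}\,\big(i[\Omega_\xi(D_r),f(r/n)]\varphi\big)(r)=0.$$
The commutator equals $n^{-1}f'(r/n)\Omega_\xi'(D_r)$, up to terms of size $O(n^{-2})$ on $O(n)$ sites. As $n\to\infty$ the oscillating cross terms vanish, and we obtain
$$(1-v)|\alpha_+|^2=(1+v)|\alpha_-|^2.$$
Both sides are positive, since $(\alpha_+,\alpha_-)\ne0$.

**Conclusion.** Apply this construction with $(\xi,V)=(\xi_1,V_{12})$ to obtain $\varphi$, $\alpha_\pm$ and $I_1$. Apply it with $(\xi,V)=(-\xi_3,V_{23})$ to obtain $\tilde\varphi$, $\tilde\alpha_\pm$ and $I_3$. Set
$$\Phi_1=G_+\varphi(r),\qquad \Phi_3=G_-\tilde\varphi(s).$$
We have $(-1)^rG_+=G_-$ and $(-1)^sG_-=G_+$. So (M3) and (M4) hold with $N_1=N_3=0$ and $\beta_\pm=\tilde\alpha_\mp$. Apply Proposition 3. ∎
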